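\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\itr}{i^{\mathrm{tr}}}
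\newcommand{\itan}{i^{\mathrm{tan}}}

\begin{document}

\title[Hypersurfaces of small height, in families]{Hypersurfaces of small height\\ in families of maps on $\bP^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Geometric Dynamical Bogomolov Conjecture of Gauthier and Vigny, and the relative Dynamical Manin-Mumford Conjecture of DeMarco and Mavraki, for hypersurfaces in every non-isotrivial family of endomorphisms of $\bP^N$ that meets a fixed Zariski-open set of maps. When $N=2$, this settles the Gauthier-Vigny conjecture for all subvarieties in these families. Over a one-dimensional base, we show that a non-preperiodic hypersurface has canonical height at least a constant divided by its degree, which is optimal. The proof has two parts. Hypersurfaces of small geometric height converge to the Green current in the complex fibers, while the Green current is never a limit of hypersurfaces whose sectional genus is small compared with their degree.
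\end{abstract}

\maketitle

\section{Introduction}

Fix integers $N\ge 2$ and $d\ge 2$, and write $\End_d^N$ for the variety of endomorphisms of $\bP^N$ of degree $d$ over $\C$. If $S$ is a smooth, irreducible, quasiprojective complex variety, then a morphism $s\mapsto f_s$ from $S$ to $\End_d^N$ determines an {\bf algebraic family}
$$\Phi:S\times\bP^N\to S\times\bP^N,\qquad \Phi(s,z)=(s,f_s(z)).$$
The family is {\bf isotrivial} if the maps $f_s$ are all conjugate. Its {\bf Green current} is $\hat T=\lim d^{-n}(\Phi^n)^*\omega$, where $\omega$ is the Fubini-Study form of $\bP^N$. An irreducible subvariety $\cX\subset S\times\bP^N$, flat over $S$ with fibers of dimension $k$, is {\bf stable} if
$$\hat T^{k+1}\wedge[\cX]=0.$$
By \cite[Theorem B]{GV}, this happens exactly when the generic fiber of $\cX$ has canonical height zero over the function field $\C(S)$.

The Geometric Dynamical Bogomolov Conjecture of Gauthier and Vigny \cite[Conjecture 1.9]{GV} predicts that a stable subvariety is $\Phi$-special or comes from an isotrivial factor. Here {\bf $\Phi$-special} means preperiodic for a polarized endomorphism which commutes with an iterate of $\Phi$ on a periodic subvariety; see \cite[\S1 and \S5.3]{DM} for the definitions. DeMarco and Mavraki \cite[Conjecture 1.1]{DM} predict that preperiodic points are Zariski dense in $\cX$ if and only if $\hat T^{r}\wedge[\cX]\ne0$, where $r$ is the least relative dimension of a $\Phi$-special subvariety containing $\cX$. Both conjectures ask that the vanishing of a current have an algebraic explanation. We provide the explanation in codimension one, for all families outside a proper subvariety of $\End_d^N$.

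\begin{theorem}\label{main}
There is a nonempty Zariski-open set $U\subset\End_d^N$ with the following property. Let $\Phi$ be a non-isotrivial algebraic family with $f_s\in U$ for at least one $s\in S$, and let $\cX\subset S\times\bP^N$ be an irreducible hypersurface which is flat over $S$. Then the following are equivalent.
\begin{enumerate}
\item $\cX$ is stable.
\item $\cX$ is $\Phi$-special.
\item $\cX$ is preperiodic for $\Phi$.
\end{enumerate}
\end{theorem}

The set $U$ does not depend on the degree of $\cX$.

\begin{cor}\label{conjectures}
Let $U$ be as in Theorem \ref{main}.
\begin{enumerate}
\item In every family that meets $U$, the Gauthier-Vigny conjecture holds for hypersurfaces. If $N=2$, it holds for all subvarieties.
\item In every non-isotrivial family that meets $U$, the DeMarco-Mavraki conjecture holds for hypersurfaces.
\item If $f\in U$ is not conjugate to a map defined over $\Qbar$, then every irreducible hypersurface of $\bP^N$ with a Zariski-dense set of $f$-preperiodic points is preperiodic.
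\end{enumerate}
\end{cor}

The Gauthier-Vigny conjecture was known for $N=1$ \cite{De}, for points in any dimension \cite[Theorem A]{GV}, and for abelian schemes \cite{GH,CGHX}. Work on both conjectures for other subvarieties has relied on a product or skew-product structure; see \cite{MS,DAO,NZ} and \cite[\S5.3]{DM}. For maps with no such structure, Fakhruddin treated the generic endomorphism \cite{Fa}, and the sparsity theorems of \cite{GTV,GT} concern families that dominate the moduli space. Theorem \ref{main} requires only a single parameter of variation. Part (3) of the corollary may be compared with the theorem of \cite{DFR} on polynomial maps of the plane.

When the base is a curve $B$, we prove a quantitative statement under explicit hypotheses. Set $K=\C(B)$, and let $\mathbf\Phi$ be the induced endomorphism of $\bP^N_{\Kbar}$. An irreducible hypersurface $\bX\subset\bP^N_{\Kbar}$, together with its Galois conjugates, defines an irreducible hypersurface $\cX\subset B\times\bP^N$. We normalize its {\bf canonical height} as
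$$\hat h(\bX)=\frac1{\deg X_t}\int_{B\times\bP^N}\hat T^{N}\wedge[\cX],$$
where $X_t$ is a general fiber of $\cX$. This is $N$ times the usual height \cite[Theorem B]{GV}, and $\hat h(\mathbf\Phi(\bX))=d\,\hat h(\bX)$. For a reduced $V\subset\bP^N$ of pure dimension $k\ge1$, with resolution $\tilde V$ and hyperplane class $H$, put
$$\kappa(V)=\frac{K_{\tilde V}\cdot H^{k-1}}{\deg V}.$$
If $V$ is irreducible and a general curve section has geometric genus $g$, then $2g-2=(\kappa(V)+k-1)\deg V$. An {\bf exceptional set} for an endomorphism $f$ is a nonempty, proper, Zariski-closed set $Z$ with $f^{-1}(Z)=Z$. Our hypotheses are:
\begin{enumerate}
\item[(H1)] every irreducible component of the critical locus of $\mathbf\Phi$ has positive height;
\item[(H2)] $\mathbf\Phi$ has no exceptional set.
\end{enumerate}

\begin{theorem}\label{gap}
Let $\Phi$ be a family over a curve satisfying {\rm(H1)} and {\rm(H2)}. There is a constant $c>0$ so that every irreducible hypersurface $\bX\subset\bP^N_{\Kbar}$ which is not preperiodic satisfies
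$$\hat h(\bX)\;\ge\;\frac{c}{\max\{1,\kappa(\bX)\}}\;\ge\;\frac c{\deg\bX}.$$
\end{theorem}

The dependence on the degree is optimal. Indeed, if $\bX$ is a critical component, then each component of $\mathbf\Phi^{-n}(\bX)$ has height $d^{-n}\hat h(\bX)$ and degree at most $d^n\deg\bX$.

Theorem \ref{gap} rests on three further results. The first is a Liouville theorem. If $T$ is a positive closed $(1,1)$-current with continuous local potentials, we call a function {\bf $T$-psh} if its sum with each local potential is plurisubharmonic (psh).

\begin{theorem}\label{liouville}
Under {\rm(H1)} and {\rm(H2)}, every $\hat T$-psh function on $B\times\bP^N$ which is bounded from above is constant.
\end{theorem}

The second is an equidistribution theorem. Equidistribution over a function field normally takes place on Berkovich spaces. Here it takes place on the complex fibers.

\begin{theorem}\label{equi}
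Assume {\rm(H1)} and {\rm(H2)}, and let $\bX_i$ be distinct irreducible hypersurfaces with $\hat h(\bX_i)\to0$. Then $[\cX_i]/\deg X_{i,t}\to\hat T$. Along a subsequence, $[X_{i,t}]/\deg X_{i,t}$ converges to the Green current of $f_t$ for almost every $t\in B$.
\end{theorem}

The third concerns a single map.

\begin{theorem}\label{genus}
Let $f\in\End_d^N$ have no exceptional set and no preperiodic critical component, and let $T$ be its Green current. If $V_i$ are reduced hypersurfaces with $[V_i]/\deg V_i\to T$, then $\kappa(V_i)\to\infty$.
\end{theorem}

The forward images of a hypersurface have bounded $\kappa$. So Theorems \ref{equi} and \ref{genus} leave no room for a stable hypersurface with infinite orbit. For maps on $\bP^1$, the principle that small height forces geometric complexity was developed by Ji and Xie \cite{JX}, who study curves in $B\times\bP^1$. Theorem \ref{genus} is also related to Dujardin's examples of non-laminar Green currents \cite{Du3}.

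\begin{remark}
We do not prove either conjecture in full. Our proof of Theorem \ref{equi} uses potentials, so it is confined to codimension one. We also say nothing about non-isotrivial families that fail (H1) or (H2), and this is where isotrivial factors and Latt\`es maps occur.
\end{remark}

\bigskip\noindent{\bf Contents of this article.} In Section \ref{deduce} we derive Theorem \ref{gap}, Theorem \ref{main} and Corollary \ref{conjectures} from Theorems \ref{equi} and \ref{genus}. Sections \ref{bounded} and \ref{small} contain the proofs of Theorems \ref{liouville} and \ref{equi}. The last two sections are independent of these. In Section \ref{discs} we show that hypersurfaces with bounded $\kappa$ converging to $T$ would fill $T^{N-1}$ with holomorphic discs. In Section \ref{tangencies} we show that these discs would have to be tangent to infinitely many postcritical hypersurfaces, and that this is impossible.

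\section{Consequences of equidistribution and genus growth}\label{deduce}

In this section we assume Theorems \ref{equi} and \ref{genus}. If $V$ is irreducible, then the ramification formula for $V\to f(V)$ gives
\begin{equation}\label{kappa}
\kappa(f(V))\le\kappa(V)/d.
\end{equation}
For a hypersurface, adjunction gives $\kappa(V)\le\deg V-N-1$.

\subsection{Proof of Theorem \ref{gap}}
Suppose there are distinct $\bX_i$ with $\kappa(\bX_i)\le1$ and $\hat h(\bX_i)\to0$. All of these data are defined over a countable subfield of $\C$. So for all but countably many $t\in B$, some isomorphism $\Kbar\simeq\C$ carries the generic fibers of $\Phi$ and of the $\cX_i$ to their fibers at $t$. For such $t$, the map $f_t$ has no exceptional set by (H2), it has no preperiodic critical component by (H1), and each $X_{i,t}$ is reduced with $\kappa(X_{i,t})\le1$. Theorems \ref{equi} and \ref{genus} now contradict each other.

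So for some $c_0>0$, the set of $\bX$ with $\kappa(\bX)\le1$ and $\hat h(\bX)\le c_0$ is finite. Decreasing $c_0$, we may assume that its members have height zero. The set is then forward invariant by \eqref{kappa}, so its members are preperiodic. If $\bX$ is not preperiodic, take the least $n\ge0$ with $d^n\ge\kappa(\bX)$. Then $\kappa(\mathbf\Phi^n(\bX))\le1$, and hence $d^n\hat h(\bX)>c_0$. The theorem follows with $c=c_0/d$. \qed

\subsection{The open set $U$}

\begin{prop}\label{open}
There is a nonempty Zariski-open $U\subset\End_d^N$ so that every non-isotrivial family over a curve which meets $U$ satisfies {\rm(H1)} and {\rm(H2)}.
\end{prop}

\begin{proof}
The maps with no exceptional set contain a nonempty Zariski-open set \cite{DS2}. If $\tilde f$ is a homogeneous lift of $f$, the critical locus of $f$ is the projection of $\{(x,v):D\tilde f_x(v)=0\}\subset\bP^N\times\bP^N$. For general $f$, this set is cut out by $N+1$ general members of an ample, base-point-free linear system, so it is irreducible by Bertini's theorem. It remains to ensure that the critical locus has positive height.

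Choose a smooth affine variety $S_0\subset\End_d^N$ which is dominant and generically finite over the moduli space. By \cite[Chapters 4--6]{YZ}, the Deligne pairing of $N$ copies of the invariant adelic line bundle along the critical divisor is a nef adelic line bundle $\overline M$ on $S_0$ over $\C$. Its degree on a curve is a positive multiple of the height of the critical divisor, and its top self-intersection is positive if the bifurcation measure is nonzero. The bifurcation measure is nonzero by \cite[Theorem C]{GTV}. So $\overline M$ is big, and $\overline M-\eps A$ is effective for some $\eps>0$ and some ample $A$ on a compactification of $S_0$ \cite[\S5.2]{YZ}. Hence $\overline M$ has positive degree on every curve that meets a certain nonempty Zariski-open $S_1\subset S_0$.

Take $U$ to consist of conjugates of maps in $S_1$, and small enough to have the two properties of the first paragraph. After a base change, a non-isotrivial family meeting $U$ is conjugate to one induced by a nonconstant map to $S_1$.
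\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{conjectures}}
In Theorem \ref{main}, (3) implies (2) by definition, and (2) implies (1) by \cite[Proposition 2.2]{DM}. Suppose that $\cX$ is stable. Choose $s_0\in S$ which is generic over a countable field of definition of $S$, $\Phi$, $\cX$ and $U$. Choose a curve $B$ through $s_0$ on which $\Phi$ is not isotrivial. The current $\hat T^N\wedge[\cX]$ vanishes over $B$ as well. By Proposition \ref{open} and Theorem \ref{gap}, the components of $X_{s_0}$ are preperiodic for $f_{s_0}$. As $s_0$ is generic, $\cX$ is preperiodic. This proves Theorem \ref{main}.

For part (1) of the corollary, it remains to consider points, which are covered by \cite[Theorem A]{GV}, and isotrivial families. After a base change and a conjugacy, an isotrivial family is constant. In that case \cite[Lemma 2.1]{DM} shows that $\cX$ is stable if and only if its projection to $\bP^N$ has the same dimension as its fibers, that is, if and only if $\cX$ is constant.

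For part (2), the condition $\hat T^r\wedge[\cX]\neq0$ holds when $r=N-1$ by \cite[Proposition 2.2]{DM}, and it holds when $r=N$ by Theorem \ref{main}. Preperiodic points are then Zariski dense in $\cX$ by \cite[Theorem 1.5]{DM}. So both conditions of the conjecture hold for every $\cX$.

For part (3), spread out $f$ and the hypersurface over a $\Qbar$-variety, so that they become the fiber at a $\Qbar$-generic point. This family is not isotrivial. Restrict it to a non-isotrivial curve through that point. The generic fiber of the hypersurface has Zariski-dense preperiodic points, so it has height zero by Zhang's inequality over function fields \cite[\S4]{Gu}. It is therefore preperiodic by Theorem \ref{gap}. \qed

\section{Bounded potentials: the proof of Theorem \ref{liouville}}\label{bounded}

In this section we show that a bounded potential is determined by its values on any divisor of positive height. Applied to the ramification divisors, this forces the potential to be constant on the fibers of $\Phi$.

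We normalize $dd^c\log|z|=\delta_0$, and we use Bedford-Taylor theory as in \cite[Chapter III]{Dem}. In particular, psh functions are locally integrable against products of currents with bounded potentials. If the potentials are continuous, then psh functions that converge in $L^1_{\rm loc}$ also converge in $L^1_{\rm loc}$ of the product. The letter $C$ denotes constants that may change from line to line, and $\pi$ denotes projection to $B$.

\subsection{Estimates near the punctures}
We are free to remove finitely many points from $B$. So assume that $B$ is affine, with smooth completion $\bar B$, and that $f_t$ has a homogeneous lift $\tilde f_t$ with coefficients regular on $B$. Fix a regular function $\tau$ on $B$ with a pole at every puncture, and set $\lambda=1+\frac12\log(1+|\tau|^2)$. The Nullstellensatz gives $|\log\|\tilde f_t(z)\|-d\log\|z\||\le C\lambda(t)$. Writing $\omega_n=d^{-n}(\Phi^n)^*\omega$, it follows that
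\begin{equation}\label{gn}
\hat T=\omega_n+dd^cg_n,\qquad |g_n|\le Cd^{-n}\lambda,\qquad \omega_n\le e^{C_n\lambda(t)}\omega\ \text{ on }\{t\}\times\bP^N.
\end{equation}
In particular $\hat T^{N+1}=0$. Let $T_t$ be the Green current of $f_t$, and let $\mu_t=T_t^N$.

\begin{lemma}\label{tail}
Let $q:Y\to\bP^N$ be a generically finite morphism of degree $e$, with $Y$ smooth and projective. For each $\eps>0$ there is an $A$, depending only on $\Phi$, $e$ and $\eps$, so that
$$\int_Y\big(-u\circ q-A\lambda(t)\big)^+\,(q^*T_t+dd^cw)^N\le\eps\lambda(t)+2Ne\|w\|_\infty$$
for all $t\in B$, all $T_t$-psh $u$ with $\sup u\ge0$, and all bounded $q^*T_t$-psh $w$.
\end{lemma}

\begin{proof}
The function $v=(-u-A\lambda)^+=\max(u,-A\lambda)-u$ is a difference of two $T_t$-psh functions. Integration by parts shows that replacing $(q^*T_t+dd^cw)^N$ by $q^*\omega_n^N$ changes the integral by at most $2Ne\|g_n\circ q+w\|_\infty$. Fix $n$ with $2Ne|g_n|\le\eps\lambda/2$. The function $u+g_0$ is $\omega$-psh with supremum at least $-C\lambda$, so Skoda's uniform estimate gives $\int e^{-u}\omega^N\le e^{C\lambda}$. Since $v\le e^{-u-A\lambda}$, we obtain $\int v\,\omega_n^N\le e^{(NC_n+C-A)\lambda}$. Now take $A$ large.
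\end{proof}

In particular, every $T_t$-psh function $u$ satisfies
\begin{equation}\label{mean}
0\le\sup u-\int u\,d\mu_t\le C\lambda(t).
\end{equation}
We will also use the {\bf domination principle} \cite[Corollary 2.5]{BEGZ}. It says that if $w_1,w_2$ are $q^*T_t$-psh on a connected $Y$, with $w_1$ bounded, and $w_2\le w_1$ almost everywhere for $(q^*T_t+dd^cw_1)^N$, then $w_2\le w_1$ everywhere.

\subsection{Divisors of positive height are sets of uniqueness}
Let $q:V\to\bar B\times\bP^N$ be a generically finite surjective morphism, with $V$ smooth and projective. Assume that $V_B\to B$ is smooth with connected fibers, and put $T=q^*\hat T$ on $V_B$. We use the same notation for $\omega_n$, $g_n$, $\lambda$ and their pullbacks.

\begin{prop}\label{unique}
Let $E\subset V$ be a prime divisor dominating $\bar B$, with $h:=\int_{E}T^N>0$. If $w_1\le w_2$ are bounded $T$-psh functions on $V_B$ which agree on $E$, then $w_1=w_2$.
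\end{prop}

\begin{proof}
{\em Step 1: a closed current that misses $E$.} If $w$ is bounded and $T$-psh, then
$$\pi_*\Big(w\sum_{j=0}^N(T+dd^cw)^j\wedge T^{N-j}\Big)$$
is a bounded function on $B$ whose Laplacian is $\pi_*(T+dd^cw)^{N+1}$. Bounded subharmonic functions on $B$ are constant, so $(T+dd^cw)^{N+1}=0$. Taking $w=(w_1+w_2)/3$, we see that every product of $N+1$ factors among $T$, $T+dd^cw_1$, $T+dd^cw_2$ vanishes.

Put $\psi=w_2-w_1$ and $\Omega=(T+dd^cw_1)^N$. Then $dd^c\psi\wedge\Omega=0$, so $dd^c(\psi^2\Omega)=2\,d\psi\wedge d^c\psi\wedge\Omega$. This positive measure vanishes too, because $\pi_*(\psi^2\Omega)$ is bounded. By the Cauchy-Schwarz inequality, the positive current
$$\Sigma=\psi\,\Omega$$
is closed. So $\pi_*\Sigma$ is a constant $a\ge0$. If $a=0$, then the domination principle gives $w_1=w_2$ on almost every fiber, and we are done. Assume that $a>0$.

We have $T\wedge\Sigma=0$. If $z$ is a local equation of $E$, then monotone convergence \cite[Chapter III, \S4]{Dem} gives
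$$dd^c(\log|z|\,\Sigma)=\lim_{\eta\to0}\psi\,dd^c\log\sqrt{|z|^2+\eta^2}\wedge\Omega=\psi\,\Omega\wedge[E]=0.$$
It follows that $\pi_*(\varphi\Sigma)$ is a subharmonic function on $B$, not identically $-\infty$, whenever
\begin{equation}\label{pole}
T+\delta[E]+dd^c\varphi\ge0\quad\text{on }V_B
\end{equation}
for some $\delta>0$. We will construct such a $\varphi$ for which $\pi_*(\varphi\Sigma)$ tends to $-\infty$ at every puncture. This contradicts the maximum principle.

{\em Step 2: a model of $E$.} Let $F$ be the pullback to $V$ of the polar divisor of $\tau$, so that $\lambda$ is a Weil function for $F$. Put $e=\deg q\,\deg\tau$, and fix a rational number $c$ with $0<ce<h$. Let $\rho$ be a Weil function for $E$. Shrinking $B$ at the outset, we may choose a homogeneous polynomial $P$ over $\mathcal O(B)$ which vanishes on $q(E)$ and has $P_t\ne0$ for all $t$. Then $\rho\le-\log\|P\circ q\|+C\lambda$. Apply Lemma \ref{tail} to $u=(\deg P)^{-1}\log\|P_t\|-g_0+C\lambda$. It yields an integer $A$ with
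\begin{equation}\label{rhoA}
\pi_*\big((\rho-A\lambda)^+\Sigma\big)\le\tfrac12ac\,\lambda+O(1).
\end{equation}
Pass to a smooth model of $V$, unchanged over $B$, on which the ideal $\mathcal O(-E)+\mathcal O(-AF)$ defines a divisor $M$. The divisor $E'=E-M$ is effective and agrees with $E$ over $B$. It has a Weil function $\rho'=(\rho-A\lambda)^++O(1)$ coming from a smooth metric.

{\em Step 3: a section.} We use Siu's inequality, in the manner of Yuan \cite{Yu}. For each $n$, take a further smooth model, unchanged over $B$, on which $\Phi^n\circ q$ extends to a morphism to $\bP^N$. Let $L_n$ be $d^{-n}$ times the pullback of the hyperplane class. It is nef, it is represented by $\omega_n$, and
$$L_n^{N+1}=0,\qquad L_n^N\cdot F=e,\qquad \liminf_n L_n^N\cdot E'\ge\liminf_n\int_E\omega_n^N\ge h.$$
By \eqref{gn}, $L_0+CF-L_n$ is pseudoeffective for a $C$ independent of $n$. So the intersection numbers of powers of $L_n$ with fixed nef classes are bounded. Write $E'-cF=H_1-H_2$, with $H_1,H_2$ ample $\mathbb Q$-divisors on the model of Step 2. For rational $0<\delta<1$, Siu's inequality gives
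\begin{align*}
\operatorname{vol}\big(L_n+\delta(E'-cF)\big)&\ge(L_n+\delta H_1)^{N+1}-(N+1)(L_n+\delta H_1)^N\cdot\delta H_2\\
&\ge(N+1)\,\delta\,(L_n^N\cdot E'-ce)-C\delta^2.
\end{align*}
Fix $\delta$ so small that this is positive for all large $n$. Then some multiple $m(L_n+\delta(E'-cF))$ has a nonzero section $s$. Its norm is bounded for the metrics given by $\omega_n$, $\rho'$ and $\lambda$, and the function
$$\varphi=\tfrac1m\log\|s\|-g_n+\delta\rho'-c\delta\lambda$$
satisfies \eqref{pole}. By \eqref{gn} and \eqref{rhoA},
$$\pi_*(\varphi\Sigma)\le a\big(Cd^{-n}-\tfrac12c\delta\big)\lambda+O(1).$$
For $n$ large, this tends to $-\infty$ at the punctures.
\end{proof}

\subsection{Proof of Theorem \ref{liouville}}
Replacing $w$ by $\max(w,-j)$, it is enough to treat a bounded $\hat T$-psh function $w$. We may also replace $B$ by a finite cover. Let
$$q=\Phi\circ p:Z\to B\times\bP^N$$
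be the Galois closure of $\Phi$, with $Z$ normal and with group $\Gamma$. After a base change, the generic fiber of $Z$ is geometrically irreducible. By purity of the branch locus and the simple connectedness of $\bP^N_{\Kbar}$, the group $\Gamma$ is generated by the inertia groups of the ramification divisors $E\subset Z$ which dominate $B$. Each such $E$ lies over the image of a critical component, so $\int_Eq^*\hat T^N>0$ by (H1).

The function $W=d\cdot(w\circ p)$ is $q^*\hat T$-psh. An element $\gamma$ of the inertia group of $E$ fixes $E$ pointwise. Apply Proposition \ref{unique}, on a resolution of $Z$ and after shrinking $B$, to $W$ and $\max(W,W\circ\gamma)$. We find that $W\circ\gamma\le W$, and equality holds because $\gamma$ has finite order. So $W$ is $\Gamma$-invariant, and $w$ is constant on the fibers of $\Phi$. Thus $w=d^{-1}w_1\circ\Phi$, where $w_1=d^{1-N}\Phi_*w$ is again bounded and $\hat T$-psh. By induction, $w=d^{-n}w_n\circ\Phi^n$ for all $n$, with $w_n$ bounded and $\hat T$-psh.

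Put $b(t)=\int w\,d\mu_t$. This function is bounded and subharmonic, so it is a constant $b$. On each fiber, the functions $w_n-d^nb$ have $\mu_t$-mean zero, so they are bounded in $L^1$. When $f_t$ has no exceptional set, Dinh and Sibony proved that $d^{-n}u\circ f_t^n\to0$ in $L^1$, uniformly for $u$ in an $L^1$-bounded family of $T_t$-psh functions \cite[Theorem 7.1]{DS1}. By (H2), we conclude that $w=b$ on all but countably many fibers, and hence everywhere. \qed

\section{Small hypersurfaces: the proof of Theorem \ref{equi}}\label{small}

In this section we show that any limit of normalized potentials of the $\cX_i$ is bounded from above, so that Theorem \ref{liouville} applies. The bound comes from the fact that distinct hypersurfaces intersect nonnegatively.

\subsection{A Poincar\'e inequality}
For differences $u,v$ of bounded $T_t$-psh functions, put
$$\cE_t(u,v)=-\int u\,dd^cv\wedge T_t^{N-1},\qquad \cE_t(v)=\cE_t(v,v)=\int dv\wedge d^cv\wedge T_t^{N-1}.$$
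The auxiliary Monge-Amp\`ere equation in the next proof is a device borrowed from estimates for Green's functions in K\"ahler geometry \cite{GPSS,GTo}.

\begin{lemma}\label{poincare}
Every bounded $T_t$-psh function $v$ satisfies
$$\int\Big|v-\int v\,d\mu_t\Big|\,d\mu_t\le C\sqrt{\lambda(t)\,\cE_t(v)}.$$
\end{lemma}

\begin{proof}
Let $m$ be a median of $v$ for $\mu_t$, and let $h$ be $(v-m)^+$ or $(m-v)^+$. It is enough to bound $\int h\,d\mu_t$. Choose a Borel set $Y\supset\{h>0\}$ with $\mu_t(Y)=1/2$. Since $T_t$ has H\"older potentials, there is a continuous $T_t$-psh function $\varphi$ with $\sup\varphi=0$ and $(T_t+dd^c\varphi)^N=2\cdot1_Y\mu_t$ \cite[Theorem B]{Holder}. The inequality for mixed Monge-Amp\`ere measures \cite{Dinew} gives $(T_t+dd^c\varphi)\wedge T_t^{N-1}\ge2^{1/N}1_Y\mu_t$. Therefore
$$(2^{1/N}-1)\int h\,d\mu_t\le\int h\,dd^c\varphi\wedge T_t^{N-1}\le\sqrt{\cE_t(h)\,\cE_t(\varphi)}.$$
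Here $\cE_t(h)\le\cE_t(v)$. By \eqref{mean}, we also have $\cE_t(\varphi)\le\int\varphi\,\big(\mu_t-(T_t+dd^c\varphi)^N\big)\le C\lambda(t)$.
\end{proof}

We measure growth at the punctures by averaging over annuli. Fix a smooth convex function $\vartheta$ on $\mathbb R$ with $\vartheta(x)=\max(x,0)$ for $|x|\ge1$, and put
$$\Av_r(P)=\frac1r\int_BP\;dd^c\vartheta(\log|\tau|-r).$$
If $P$ is subharmonic on $B$, then Jensen's formula gives
\begin{equation}\label{jensen}
\lim_{r\to\infty}\Av_r(P)=\int_Bdd^cP.
\end{equation}
In particular, $\Av_r(\lambda)\to\deg\tau$.

\subsection{Proof of Theorem \ref{equi}}
Each $\bX_i$ has finitely many conjugates, so we may assume that the $\cX_i$ are distinct. Put $S_i=[\cX_i]/\deg X_{i,t}$ and $\nu_i=\pi_*(\hat T^N\wedge S_i)$. The measure $\nu_i$ has mass $h_i=\hat h(\bX_i)$. Define $u_i$ on $B\times\bP^N$, fiber by fiber, by
$$T_t+dd^cu_i=S_{i,t},\qquad\int u_i\,d\mu_t=0.$$
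On the total space we then have $\hat T+dd^cu_i=S_i-\pi^*\nu_i$. Fix a puncture $b_0$, and let $p_i$ be the Green potential of $\nu_i-h_i\delta_{b_0}$ on $\bar B$. Then $dd^cp_i=\nu_i$ on $B$, $p_i\le Ch_i\lambda$, and $p_i\to0$ in $L^1_{\rm loc}$. The function $U_i=u_i+p_i$ is therefore a $\hat T$-psh potential of $S_i$. By \eqref{mean}, the sequence $U_i$ is relatively compact in $L^1_{\rm loc}$. Both assertions of the theorem will follow if we show that $U_i\to0$. So pass to a subsequence with $U_i\to U_\infty$.

Fix $0<\eps<1$. By Lemma \ref{tail}, there is an $A$ so that $\tilde u_i=\max(u_i,-A\lambda)$ satisfies $0\le\int\tilde u_i\,d\mu_t\le\eps\lambda$ for all $i$ and $t$. For $i\ne j$, put
$$I_{ij}(t)=\int u_i\,S_{j,t}\wedge T_t^{N-1}.$$
As $S_i\wedge S_j\ge0$, we have $dd^cI_{ij}\ge-\nu_i-\nu_j$. Applying \eqref{jensen} to $I_{ij}+p_i+p_j$, we get
\begin{equation}\label{mutual}
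\liminf_{r\to\infty}\Av_r(I_{ij})\ge-h_i-h_j.
\end{equation}
On a fiber, the inequalities $\tilde u_j\ge u_j$ and $\tilde u_i\ge u_i$ and an integration by parts give
\begin{align*}
\cE_t(\tilde u_j,\tilde u_i)&\le\eps\lambda-\int u_j\,(T_t+dd^c\tilde u_i)\wedge T_t^{N-1}\\
&=\eps\lambda+\int\tilde u_i\,d\mu_t-\int\tilde u_i\,S_{j,t}\wedge T_t^{N-1}\;\le\;2\eps\lambda-I_{ij}.
\end{align*}
We also have $\cE_t(\tilde u_i)\le(A+\eps)\lambda$. Let $\tilde v_M$, $V_M$ and $\bar h_M$ be the averages over $i\le M$ of $\tilde u_i$, $U_i$ and $h_i$. Summing over $i$ and $j$, and using \eqref{mutual}, we obtain
$$\limsup_{r\to\infty}\Av_r\big(\cE_t(\tilde v_M)\big)\le C\,(\eps+A/M+\bar h_M).$$

For a real number $b$, the function $P_M(t)=\int\max(V_M,b)\,d\mu_t$ is subharmonic. By Lemma \ref{poincare},
$$P_M\le|b|+C\bar h_M\lambda+\eps\lambda+C\sqrt{\lambda\,\cE_t(\tilde v_M)}.$$
So \eqref{jensen} and the Cauchy-Schwarz inequality show that $\limsup_M\int_Bdd^cP_M\le C\sqrt\eps$. Since $\eps$ is arbitrary and $V_M\to U_\infty$, the function $\int\max(U_\infty,b)\,d\mu_t$ is harmonic on $B$. It is bounded from below, so it is constant.

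Take $b$ to be an upper bound for $U_\infty$ over some disc in $B$. Then this constant equals $b$. So $U_\infty\le b$ holds $\mu_t$-almost everywhere for almost every $t$, and the domination principle gives $U_\infty\le b$ everywhere. By Theorem \ref{liouville}, $U_\infty$ is constant. Finally, $\int U_\infty\,d\mu_t=\lim p_i=0$. \qed

\section{Discs in the Green current}\label{discs}

From now on $f$ is a single endomorphism of $\bP^N$ with no exceptional set. We write $T=\omega+dd^cg$ for its Green current, where $g$ is H\"older continuous, and we put
$$\mu=T^N,\qquad\Theta=T^{N-1},\qquad\sigma=\Theta\wedge\omega.$$
Thus $f^*\Theta=d^{N-1}\Theta$ and $f_*\Theta=d\,\Theta$. For a reduced hypersurface $\Delta$ of an open subset of $\bP^N$, put $\nu_\Delta=\Theta\wedge[\Delta]$. This measure gives no mass to analytic subsets of $\Delta$ of smaller dimension.

Limits of varieties of small genus are made of discs, by the work of Dujardin \cite{Du1} and Dinh \cite{Dinh}. In this section we prove a version of this fact which controls the mass with respect to $T$, and we study how the discs meet a hypersurface.

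\subsection{Plaques}
Let $\bB$ be the unit ball of $\C^k$. An {\bf $r$-plaque} is a holomorphic map $\gamma:2\bB\to\bP^N$ which, in an affine chart of some unitary coordinate system, has the form $\gamma(\zeta)=(b+r\zeta,\psi(\zeta))$ and satisfies $\|\gamma\|\le1/r$. The $r$-plaques form a compact family of embeddings.

\begin{lemma}\label{plaques}
Given $1\le k<N$, $\kappa_0$ and $\eps>0$, there are $r,C>0$ with the following property. Every reduced $V\subset\bP^N$ of pure dimension $k$ with $\kappa(V)\le\kappa_0$ contains a collection of at most $C\deg V$ $r$-plaques $\gamma_a$ such that
\begin{enumerate}
\item their lifts to the normalization of $V$ cover no point more than $C$ times, and
\item the sets $\gamma_a(\frac12\bB)$ cover $V$ outside a set of $T^k\wedge[V]$-measure at most $\eps\deg V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta=\deg V$, and choose generic unitary coordinates. Consider one of the $N+1$ affine charts, say $z_l=x_l/x_0$, and a choice $p$ of $k$ of its coordinates. Then $p$ extends to a morphism $\tilde V\to\bP^k$ of degree $\delta$. Its Jacobian $J$ is a section of $K_{\tilde V}+(k+1)H$. At a point $y\in\tilde V$ where $x_0J\ne0$, expand
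$$z=\sum_{m\ge0}P_m\big(y;\,p-p(y)\big)$$
in homogeneous polynomials. Let $v(y)$ be the upper semicontinuous regularization of $\sup_m\frac1{m+1}\log^+\|P_m(y;\cdot)\|$, where the norm is the supremum on $\bB$.

By the inverse function theorem, $p$ has a local inverse on a ball about $p(y)$ of radius comparable to $\|x_0J(y)\|^2$, and on this ball $\|z\|=O(1/\|x_0(y)\|)$. Cauchy's estimates give $v\le-2\log\|x_0J\|+O(1)$, with a constant depending on $V$. So $v$ is psh where $x_0J\neq0$, and on all of $\tilde V$ we have
\begin{equation}\label{dsh}
dd^cv\ge-2[x_0J=0].
\end{equation}

We claim that for large $a$, the set $\{v>a,\ \max|z_l|\le1\}$ has measure at most $C\delta e^{-2a}$ for the pullback of Lebesgue measure by $p$. Let $Z$ be the divisor of $x_0J\prod_lx_l(x_l-x_0)$, where $l$ runs over the coordinates not in $p$. Over a general line of $\C^k$, the divisor $Z$ has at most $C\delta$ points, counted with multiplicity. Consider a disc of radius $\rho$ in this line. The components of its preimage that meet $Z$ have total degree at most twice the number of points of $Z$ above the disc. Integrate over the centers of the discs and over the directions of the lines. We find that, for $y$ outside a set of measure $C\delta\rho^2$, and for at least half of all directions, the inverse of $p$ at $y$ extends to the disc of radius $\rho$ and avoids $Z$. In those directions, Schottky's theorem bounds $z$ on the disc of radius $\rho/2$, so that $\|P_m\|\le C(2/\rho)^m$ there. A homogeneous polynomial of degree $m$ which is bounded by $1$ on half of the unit sphere is bounded by $C^m$ on all of it \cite{SW}. Hence $v(y)\le\log(C/\rho)$ for almost all such $y$, which proves the claim.

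Now let $\chi$ be the minimum, over all charts and all choices of $p$, of the functions
$$1+\big(\max(v,a)-\max(v,2a)\big)/a.$$
The unit polydiscs of the charts cover $\bP^N$, and on each of them $\omega^k$ is bounded by a multiple of the sum of the pullbacks of Lebesgue measure. So the claim gives $\int_{\tilde V}\chi\,\omega^k\le C\delta e^{-2a}$. The functions $\max(v,a)$ and $\max(v,2a)$ also satisfy \eqref{dsh}. It follows that $dd^c\chi$ is a difference of two positive closed currents whose degrees against $H^{k-1}$ are at most $C\delta/a$. Therefore
$$\int_{\tilde V}\chi\,T^k=\int_{\tilde V}\chi\,\omega^k+\sum_{j=0}^{k-1}\int_{\tilde V}g\,dd^c\chi\wedge T^j\wedge\omega^{k-1-j}\le C\delta/a.$$
Choose $a$ with $C/a\le\eps$.

At a point $y$ with $\chi(y)<1$, we have $v(y)<2a$ for some $p$. The germ of $V$ at $y$ then extends to a graph over the ball of radius $e^{-2a}/2$, on which $\|z\|\le2e^{2a}$. So if $r$ is small in terms of $a$, then $y\in\gamma(\frac12\bB)$ for an $r$-plaque $\gamma$ whose center $b$ lies in a fixed lattice of mesh $r/4k$. The number of pairs $(p,b)$ that occur is bounded. For each pair there are at most $\delta$ plaques, and they are disjoint in the normalization.
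\end{proof}

\subsection{Admissible families}
Consider pairs $(\gamma,\varphi)$, where $\gamma$ is a nonconstant holomorphic map from the unit disc to $\bP^N$, and $\varphi\ge0$ is continuous with compact support in the disc. A finite measure $\fm$ on the space of pairs defines a positive current $\Theta_\fm$ by
$$\langle\Theta_\fm,\theta\rangle=\iint\varphi\,\gamma^*\theta\,d\fm.$$
We call $\fm$ an {\bf admissible family} if $\Theta_\fm\le\Theta$. In this case the pairs $(f^n\circ\gamma,\varphi)$, with the measure $d^{-n}\fm$, form another admissible family $\fm_n$. For a psh function $\ell$ on an open set, regularization and Fatou's lemma give
\begin{equation}\label{fatou}
\int\gamma_*\big(\varphi\,dd^c(\ell\circ\gamma)\big)\,d\fm\le dd^c\ell\wedge\Theta.
\end{equation}
In particular, the {\bf intersection measure}
$$i(\fm,\Delta)=\int\gamma_*\big(\varphi\,\gamma^*[\Delta]\big)\,d\fm$$
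satisfies $i(\fm,\Delta)\le\nu_\Delta$. So we may always assume that an intersection point is a general point of $\Delta$. Let $z$ be a local equation of $\Delta$. A zero $s_0$ of $z\circ\gamma$ is {\bf transverse} if it is simple, and it is {\bf tangent} if $|(z\circ\gamma)'(s)|/\|\gamma'(s)\|\to0$ as $s\to s_0$. We write $\itr$ and $\itan$ for the corresponding parts of $i$.

The {\bf $T$-mass} of $\fm$ is $\|\fm\|_T=\iint\varphi\,\gamma^*T\,d\fm\le1$. We call $\fm$ {\bf tame} if its discs are restrictions of $r$-plaques for a fixed $r$, its functions $\varphi$ are bounded in $C^2$, and $\int\gamma_*(dA)\,d\fm\le C\sigma$, where $dA$ is area measure on the disc. For a tame family, the mass of $\Theta_{\fm_n}$ tends to $\|\fm\|_T$.

\begin{prop}\label{exist}
Suppose that $[V_i]/\deg V_i\to T$, for reduced hypersurfaces $V_i$ with $\kappa(V_i)$ bounded above. Then there are tame admissible families with $T$-mass arbitrarily close to $1$.
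\end{prop}

\begin{proof}
For general unitary maps $U_1,\dots,U_{N-1}$, the intersection $Y=U_1V_i\cap\dots\cap U_{N-1}V_i$ is a reduced curve. By Kleiman's transversality theorem, its normalization is the fiber product of the resolutions. So
$$\kappa(Y)=(N-1)\kappa(V_i)+(N-2)(N+1).$$
Average $[Y]/\deg Y$ over independent $U_j$ with a smooth distribution. The result is the $(N-1)$-st power of a smoothing of $[V_i]/\deg V_i$. Let $i\to\infty$, and then let the distribution concentrate at the identity. Since $g$ is continuous, these powers converge to $\Theta$. Thus $\Theta$ is a limit of finite convex combinations of currents $[Y]/\deg Y$, with $\kappa(Y)$ bounded above.

Apply Lemma \ref{plaques} to each $Y$. Fix a smooth cutoff function on the unit disc which equals $1$ on the half disc, and transport it to each plaque. Let $\Psi$ be the sum of these functions on the normalization of $Y$. Multiply each of them by $\beta(\Psi)$, where $\beta\ge0$ is smooth and $x\beta(x)\le1$, with equality for $x\ge1$. We obtain functions $\varphi_a$, bounded in $C^3$, whose sum is at most $1$ and equals $1$ on the half discs. The measures $(\deg Y)^{-1}\sum_a\delta_{(\gamma_a,\varphi_a)}$ have bounded mass, and they live on a compact set of pairs. Any weak limit of their convex combinations is admissible. It is tame by part (1) of the lemma, and its $T$-mass is at least $1-\eps$ by part (2).
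\end{proof}

\subsection{Intersections with a fixed hypersurface}

\begin{lemma}\label{decay}
If $\ell$ is psh near a compact set $L\subset\bP^N$, then $d^{-n}\int(1_L|\ell|)\circ f^n\,d\sigma\to0$.
\end{lemma}

\begin{proof}
Put $\Lambda=d^{-N}f_*$, acting on functions. The invariance of $T$ gives
$$d^{-n}f^n_*\sigma=\Theta\wedge\big(d^{-n}T-dd^c\Lambda^ng\big).$$
Since $f$ has no exceptional set, $d^{-nN}(f^n)^*\delta_x\to\mu$ uniformly in $x$ \cite{DS3}. So $\Lambda^ng$ converges uniformly to a constant. The positive current in parentheses thus has local potentials tending uniformly to zero, and the Chern-Levine-Nirenberg inequality completes the proof.
\end{proof}

\begin{lemma}\label{geometric}
Assume the hypothesis of Proposition \ref{exist}. Let $\Delta=\{z=0\}$ be a hypersurface in an open set $O$, let $\chi\ge0$ be a test function on $O$, and let $\eps>0$. Then some admissible family $\fm$ satisfies
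$$\int\chi\,di(\fm,\Delta)\ge\int\chi\,d\nu_\Delta-\eps.$$
\end{lemma}

\begin{proof}
Put $\ell=\log|z|$ and $L=\supp\chi$, and let $\ell'$ be a smooth psh approximation of $\ell$. Let $\fm$ be tame and admissible, and write $\eta=f^n\circ\gamma$. As $|d\varphi|^2\le C\varphi$, we have
$$\big|dd^c\big(\varphi\cdot(\chi\circ\eta)\big)\big|\le C_\chi\,\varphi\,\eta^*\omega+C_{\chi,\fm}\,dA.$$
Integrating by parts on each disc, we find that
$$\Big|\int\chi\,di(\fm_n,\Delta)-\int\chi\,dd^c\ell'\wedge\Theta_{\fm_n}\Big|\le C_\chi\int_L|\ell-\ell'|\,d\sigma+C_{\chi,\fm}\,d^{-n}\!\int(1_L|\ell-\ell'|)\circ f^n\,d\sigma.$$
First choose $\ell'$ so that the first term on the right is small and $\int\chi\,dd^c\ell'\wedge\Theta$ is close to $\int\chi\,d\nu_\Delta$. Next choose $\fm$ with $T$-mass so close to $1$ that $\int\chi\,dd^c\ell'\wedge(\Theta-\Theta_{\fm_n})$ is small for all large $n$. By Lemma \ref{decay}, the family $\fm_n$ has the required property for large $n$.
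\end{proof}

\subsection{Intersections with nearby hypersurfaces}
The next lemma says that moving a hypersurface destroys almost all tangencies. It plays the role of \cite[Lemma 6.4]{BLS}, but our hypersurfaces are allowed to cross one another.

\begin{lemma}\label{perturb}
Let $O\simeq\C\times\bB$ be an open subset of $\bP^N$, with coordinates $(z,y)$. Let $\Delta=\{z=0\}$ and $\Delta_j=\{z=\psi_j(y)\}$, where the $\psi_j\not\equiv0$ are holomorphic and tend uniformly to $0$. Given an admissible family $\fm$ and a test function $\chi\ge0$ on $O$, there is a subsequence along which
$$\liminf_j\int\chi\,d\itr(\fm,\Delta_j)\ge\int\chi\,di(\fm,\Delta).$$
\end{lemma}

\begin{proof}
Choose a ball $\bB'\Subset\bB$ containing the projection of $\supp\chi$. For a psh function $v$ on $\bB$, let $v^\rho(y)$ be its supremum on the ball $B(y,\rho)$. We first show that there is a $\beta>0$ with
\begin{equation}\label{holder}
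\int_{\bB'}(v^\rho-v)\,d\nu_\Delta\le C\rho^\beta,
\end{equation}
uniformly for negative $v$ in an $L^1_{\rm loc}$-bounded family. For Lebesgue measure, this follows by comparing $v^\rho$ with the mean of $v$ over balls of radius $\sqrt\rho$.

Now $\nu_\Delta=(dd^cG)^{N-1}$, with $G$ psh and $\alpha$-H\"older. We insert the factors $dd^cG$ one at a time. Let $G_\eta$ be the regularization of $G$ at scale $\eta$. Put $G'=G_\eta+C\eta^\alpha(\|y\|^2-b^2)$, where $b$ is slightly larger than the radius of the current ball. Then $\max(G,G')$ equals $G$ on that ball, and $\max(G,G')-G'$ has compact support and is $O(\eta^\alpha)$. Write $h=v^\rho-v$, and let $\Xi$ be the product of the other factors. Integration by parts gives
$$\int h\,dd^cG\wedge\Xi\le C\eta^{-2}\int h\,dd^c\|y\|^2\wedge\Xi+C\eta^\alpha,$$
where the integral on the right is over a slightly larger ball. Taking $\eta$ to be a small power of $\rho$ at each step proves \eqref{holder}.

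Put $L_j=-\sup_{\bB'}\log|\psi_j|\to\infty$ and $\rho_j=L_j^{-2/\beta}$. Apply \eqref{holder} to $v=L_j^{-1}\log|\psi_j|$. It shows that $(\log|\psi_j|)^{\rho_j}-\log|\psi_j|\to0$ in $L^1(\bB',\nu_\Delta)$. Pass to a subsequence which converges almost everywhere. For $\nu_\Delta$-almost every $y\in\bB'$ and all large $j$, we then have $|\psi_j|\le2|\psi_j(y)|$ on $B(y,\rho_j)$. Consequently
\begin{equation}\label{logder}
\psi_j\ne0\quad\text{and}\quad\|d\psi_j/\psi_j\|\le C/\rho_j\qquad\text{on }B(y,\rho_j/10).
\end{equation}

Suppose that a disc $\gamma(s)=(z(s),y(s))$ meets $\Delta$ at such a point when $s=s_0$, with multiplicity $e$. For large $j$, the equation $z(s)=\psi_j(y(s))$ has $e$ roots near $s_0$, and they satisfy $|s-s_0|\le C\exp(-L_j/e)$. This is much smaller than $\rho_j$. At each root, the logarithmic derivative of $z(s)$ has size comparable to $1/|s-s_0|$, while that of $\psi_j(y(s))$ is $O(1/\rho_j)$ by \eqref{logder}. So all $e$ roots are simple. Since $i(\fm,\Delta)\le\nu_\Delta$, this applies to almost every intersection point, and Fatou's lemma concludes the proof.
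\end{proof}

We will apply Lemma \ref{perturb} to the plaques of an infinite orbit.

\begin{lemma}\label{accumulate}
Let $D$ be an irreducible hypersurface which is not preperiodic, and put $D_j=f^j(D)$. Suppose that $\nu_j'\le\nu_{D_j}$ are measures of mass at least $c\deg D_j$, with $c>0$. Then, along a subsequence, there are $O$, $\Delta$ and $\Delta_j\subset D_j$ as in Lemma \ref{perturb}, a test function $\chi\geq0$ on $O$, and a constant $c'>0$, so that $\int_{\Delta_j}\chi\,d\nu_j'\ge c'$.
\end{lemma}

\begin{proof}
By \eqref{kappa}, we may apply Lemma \ref{plaques} to all the $D_j$, with $\eps=c/2$. Each $D_j$ then contains an $r$-plaque $\gamma_j$ with $\nu_j'(\gamma_j(\frac12\bB))\ge c/2C$. A subsequence of these plaques converges, and we straighten the limit graph to $\{z=0\}$. The $D_j$ are distinct and irreducible, so at most one of them contains the limit.
\end{proof}

\section{Forced tangencies: the proof of Theorem \ref{genus}}\label{tangencies}

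In this section $f$ satisfies the hypotheses of Theorem \ref{genus}. We first show that the discs of all admissible families follow a single totally invariant line field. A count of ramification then produces tangencies with one postcritical hypersurface, and the line field carries them to all of its images.

\subsection{Growth of tangent vectors}
For a tangent vector $v$ to $\bP^N$, put
$$Q(v)=\limsup_{n\to\infty}d^{-n/2}\|Df^n(v)\|\in[0,\infty],$$
so that $Q(Df(v))=\sqrt d\,Q(v)$. Let $E_x$ be the linear subspace $\{Q=0\}$ of the tangent space at $x$. The expansion estimate in the next proof follows Berteloot and Dupont \cite{BD} and Dujardin \cite{Du2}.

\begin{lemma}\label{growth}
\begin{enumerate}
\item For $\sigma$-almost every $x$, we have $\dim E_x\le1$.
\item For $\mu$-almost every $x$, we have $Q(v)\ge\|v\|$ for all vectors $v$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
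Let $\Pi$ be a very general hyperplane, and put $k=N-1$. Then $f^n:\Pi\to f^n(\Pi)$ is the normalization map for every $n$, and $\kappa(f^n(\Pi))\le0$. Fix $\eps>0$, and lift the plaques of $f^n(\Pi)$ given by Lemma \ref{plaques} to maps $\hat\gamma_a:\bB\to\Pi$. Each $\hat\gamma_a(\frac12\bB)$ has $\nu_\Pi$-measure at most $Cd^{-nk}$, and
$$\sum_a\int_\bB\|D\hat\gamma_a\|^2\le C\int_\Pi\omega\wedge(f^n)^*\omega^{k-1}=Cd^{n(k-1)}.$$
So the lifts with energy greater than $Md^{-n}$ account for measure at most $C/M$. For the others, when $n$ is large, the small-energy estimate for harmonic maps \cite{Sch} gives $\|D\hat\gamma_a\|^2\le CMd^{-n}$ on $\frac12\bB$. Thus there is a $c>0$ so that, for each large $n$, outside a set of measure $2\eps$, we have $\|Df^n(v)\|\ge c\,d^{n/2}\|v\|$ for all $v$ tangent to $\Pi$. As $\eps$ is arbitrary, $E_x$ meets the tangent space of $\Pi$ trivially for $\nu_\Pi$-almost every $x$. Since $\sigma$ is the average of the measures $\nu_\Pi$, this proves (1).

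By Briend and Duval \cite{BrD}, for each $\eps$ there is an $r>0$ so that, for every $n$ and all $x$ outside a set of $\mu$-measure $\eps$, the map $f^n$ has an inverse branch on $B(f^n(x),r)$ through $x$. Use these branches, over a fixed finite cover by small balls, in place of the $\hat\gamma_a$. The same argument, with $k=N$, shows that $E_x=0$ for $\mu$-almost every $x$.

So $Q$ is a norm on the measurable subbundle $W=\{Q<\infty\}$, and $d^{-1/2}Df$ acts on $W$ by isometries. It therefore preserves the Hermitian metrics defined by the John ellipsoids of $Q$. The induced map on the bundle of unitary frames of $W$ preserves the product of $\mu$ with Haar measure. By Poincar\'e recurrence, some frame is recurrent over almost every $x$. At such a point, each $v\in W_x$ is an accumulation point of the sequence $d^{-n/2}Df^n(v)$. This proves (2).
\end{proof}

\begin{lemma}\label{rescale}
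Let $\eta_n$ be holomorphic maps to $\bP^N$, defined on discs that exhaust $\C$. Suppose that $\eta_n^*T\to q\,dA$ for a constant $q\ge0$. Then a subsequence converges locally uniformly to a map $\eta:\C\to\bP^N$ with $\eta^*T=q\,dA$. If $q=0$, then $\eta$ is constant.
\end{lemma}

\begin{proof}
Let $G=\log\|\cdot\|+g$ be the Green function on $\C^{N+1}$. On a fixed disc, choose potentials of $\eta_n^*T$ which converge in $L^1$ to a smooth function $\psi$. Choose lifts $\tilde\eta_n$ so that $G\circ\tilde\eta_n$ are these potentials. The lifts are locally bounded. Any limit $\tilde\eta$ satisfies $G\circ\tilde\eta=\psi$, so it does not vanish. This gives the convergence. If $q=0$, then $\eta$ has an entire lift with $G\circ\tilde\eta=0$, and this lift is bounded.
\end{proof}

Given a disc $\gamma$, let $q(s)$ be the density of the absolutely continuous part of $\gamma^*T$. By Lebesgue's differentiation theorem, for almost every $s$ the lemma applies, with $q=q(s)$, to the maps
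\begin{equation}\label{zoom}
\eta_n(\zeta)=f^n\big(\gamma(s+d^{-n/2}\zeta)\big).
\end{equation}

\subsection{An invariant line field}

\begin{prop}\label{line}
Let $\fm$ be admissible. For $\fm$-almost every $(\gamma,\varphi)$ and almost every $s$ with $\varphi(s)>0$, the vector $\gamma'(s)$ spans $E_{\gamma(s)}$.
\end{prop}

\begin{proof}
Where $q(s)=0$, Lemma \ref{rescale} gives $\eta_n'(0)\to0$, which means that $Q(\gamma'(s))=0$. In view of Lemma \ref{growth}(1), it is enough to show that $q=0$ almost everywhere on $\{\varphi>0\}$.

Suppose not. Then for some $M$, the set $\mathcal A$ of triples $(\gamma,\varphi,s)$ with
$$\varphi(s)\ge1/M,\qquad 1/M\le q(s)\le M,\qquad |s|\le1-1/M$$
has positive measure for $\fm\times dA$. Let $\mathcal B$ be the space of entire curves $\eta$ with $\eta^*T=q\,dA$ for a constant $q\in[1/M,M]$. It is compact by Lemma \ref{rescale}. Push the measure on $\mathcal A$ forward by \eqref{zoom}. By the same lemma, a subsequence of the resulting measures converges to a nonzero measure $\fb$ on $\mathcal B$.

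Translation is continuous on $L^1(dA)$, so $\fb$ is invariant under translations of $\C$. By \eqref{fatou}, the distribution of $\eta(0)$ under $\fb$ is at most $M^2\mu$. Since $\fm_n$ is admissible, every positive $(1,1)$-form $\theta$ satisfies
$$\int\frac{\eta^*\theta}{dA}(0)\,d\fb\le M\langle\Theta,\theta\rangle.$$
Divide $\fb$ by $M$, and equip each $\eta$ with a fixed smooth cutoff function of integral $1$. By translation invariance, this is an admissible family, which we also call $\fb$. Translation invariance also shows that, in an integration by parts, the terms containing a derivative of the cutoff function have mean zero. So $\Theta_\fb$ is closed and nonzero, and
\begin{equation}\label{closed}
i(\fb,\{z=0\})=dd^c\big(\log|z|\,\Theta_\fb\big).
\end{equation}

Let $D$ be a critical component and put $D_j=f^j(D)$. We claim that $\itr(\fb,D_j)=0$ for $j\ge1$. The space $\mathcal B$ is compact and is preserved by the rescaling \eqref{zoom}, so $Q(\eta'(s))$ is uniformly bounded on it. Near a general point of $D$, the map $f^j$ has the form $(w,y)\mapsto(w^e,y)$ with $e\ge2$. Suppose that $\eta$ crosses $D_j$ transversely at the image of this point, when $s=s_0$. Then its local lifts $\hat\eta$ satisfy $\|\hat\eta'(s)\|\to\infty$ as $s\to s_0$. But for almost every $\eta$ and $s$, Lemma \ref{growth}(2) applies at all preimages of $\eta(s)$, and it gives
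$$\|\hat\eta'(s)\|\le Q(\hat\eta'(s))=d^{-j/2}Q(\eta'(s))\le C.$$
This proves the claim.

By \eqref{closed}, the mass of $\nu_j'=i(\fb,D_j)$ is a fixed positive multiple of $\deg D_j$. As $D$ is not preperiodic, Lemma \ref{accumulate} gives $\Delta_j\to\Delta$ with $\int\chi\,di(\fb,\Delta_j)\ge c'$. Since $\log|z-\psi_j|\to\log|z|$ in $L^1_{\rm loc}(\sigma)$, it follows from \eqref{closed} that $\int\chi\,di(\fb,\Delta)\ge c'$. Lemma \ref{perturb} now contradicts the claim.
\end{proof}

\subsection{Counting ramification}

\begin{prop}\label{tangent}
Suppose there is a tame admissible family with positive $T$-mass. Then there are an admissible family $\fm'$ and a non-preperiodic irreducible hypersurface $D$ so that $\itan(\fm',D)\ne0$ and no $f^j(D)$, $j\ge0$, is a critical component.
\end{prop}

\begin{proof}
Let $\fm$ be the given family. Let $R$ be the ramification divisor of $f$, so that $R_n=\sum_{j<n}(f^j)^*R$ is that of $f^n$. Let $J_n$ be the Fubini-Study norm of the Jacobian of $f^n$. For a disc $\eta$, let $\Ram(\eta)$ be the zero divisor of $\eta'$. We have
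$$dd^c\log J_n=[R_n]+(N+1)\big(\omega-(f^n)^*\omega\big),\qquad dd^c\log\|\eta'\|\ge\Ram(\eta)-2\eta^*\omega.$$
Put $\eta_n=f^n\circ\gamma$ and $u_n=\log\big(J_n\circ\gamma/\|\eta_n'\|\big)$. Subtracting, we obtain
\begin{equation}\label{plucker}
\gamma^*[R_n]-\Ram(\eta_n)\ge(N-1)\,\eta_n^*\omega-(N+1)\,\gamma^*\omega+dd^cu_n.
\end{equation}
Since $C^{-n}J_n\circ\gamma\le\|\eta_n'\|\le C^n$, we have $|u_n|\le Cn+\sum_{j<n}|\log J_1|\circ\eta_j$. By tameness and Lemma \ref{decay}, it follows that $\iint|u_n|\,dA\,d\fm=o(d^n)$. So the integral of the right side of \eqref{plucker} against $\varphi\,d\fm$ is
$$(N-1)\,d^n\,\|\fm\|_T+o(d^n).$$
This is positive for large $n$, because $N\ge2$. The left side of \eqref{plucker} is the sum over $j<n$ of the divisors
$$\eta_j^*[R]-\Ram(\eta_{j+1})+\Ram(\eta_j).$$
Hence, for some $j$ and for a set of discs of positive measure, this divisor is positive at a point $s_0$ with $\varphi(s_0)>0$.

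As $\Ram(\eta_{j+1})\ge\Ram(\eta_j)$, the point $\eta_j(s_0)$ lies on a critical component $R'$, and we may assume that it is a general point of $R'$. There $f$ has the form $(w,y)\mapsto(w^e,y)$. Let $a$ and $b$ be the orders at $s_0$ of $w\circ\eta_j$ and $y\circ\eta_j-y(\eta_j(s_0))$. The divisor has multiplicity
$$a(e-1)-\min(ae,b)+\min(a,b)$$
at $s_0$, and this is zero if $b\ge ae$. So $b<ae$, which says that $\eta_{j+1}$ is tangent to $f(R')$.

The same normal form, with $e\ge1$, holds at a general point of any hypersurface, and it shows that $f$ preserves tangency. So $\itan(\fm_{j+l},f^l(R'))\ne0$ for all $l\ge1$. Since $R'$ is not preperiodic, only finitely many of its images are critical. Take $D=f^l(R')$ and $\fm'=\fm_{j+l}$, with $l$ large.
\end{proof}

\subsection{End of the proof}
Suppose that Theorem \ref{genus} fails. After passing to a subsequence, the hypothesis of Proposition \ref{exist} holds. Let $\fm'$ and $D$ be given by Proposition \ref{tangent}, and put
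$$D_j=f^j(D),\qquad\nu_j'=\frac{\deg D_j}{\deg D}\,f^j_*\,\itan(\fm',D).$$
We claim that {\em every} admissible family $\fm$ satisfies
\begin{equation}\label{disjoint}
\nu_j'+\itr(\fm,D_j)\le\nu_{D_j}.
\end{equation}

Near a general point of $D$, the map $f^j$ restricts to a biholomorphism $h$, and $\Theta=d^{j(N-1)}h_*\Theta$ on its image. So both $\Theta_\fm$ and $\Theta'=d^{j(N-1)}h_*\Theta_{\fm'}$ are dominated by $\Theta$ there. By Proposition \ref{line} and the invariance of $E_x$, the discs of both currents are directed by $E_x$. Let $z$ be a local equation of $D_j$, and let $\alpha(x)$ be the norm of $dz$ on $E_x$. Put $\theta_\eps=dd^c\log\sqrt{|z|^2+\eps^2}$. For every $\delta>0$, we have
$$1_{\{\alpha<\delta\}}\,\Theta'\wedge\theta_\eps+1_{\{\alpha\ge\delta\}}\,\Theta_\fm\wedge\theta_\eps\le\Theta\wedge\theta_\eps.$$
Along a disc, $\alpha$ tends to $0$ at a tangent point, and it has a positive limit at a transverse point. Let $\eps\to0$ and then $\delta\to0$. Fatou's lemma gives
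$$d^{j(N-1)}h_*\,\itan(\fm',D)+\itr(\fm,D_j)\le\nu_{D_j}.$$
Averaging over the $d^{j(N-1)}\deg D/\deg D_j$ sheets of $D\to D_j$ proves \eqref{disjoint}.

The mass of $\nu_j'$ is a fixed positive multiple of $\deg D_j$. So Lemma \ref{accumulate} provides $\Delta_j\to\Delta$, a test function $\chi$, and a constant $c'>0$. By Lemma \ref{geometric}, we may choose $\fm$ with
$$\int\chi\,di(\fm,\Delta)\ge\int\chi\,d\nu_\Delta-c'/2.$$
On the other hand, \eqref{disjoint} gives
$$c'+\int\chi\,d\itr(\fm,\Delta_j)\le\int\chi\,d\nu_{\Delta_j},$$
and the right side converges to $\int\chi\,d\nu_\Delta$. These two inequalities contradict Lemma \ref{perturb}, and Theorem \ref{genus} follows. \qed

\end{document}
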